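\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
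\newcommand{\m}{\mathsf{m}}
\newcommand{\fr}{\mathbf{g}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[The singularity conjecture for cocompact lattices]{The singularity conjecture for cocompact lattices in $\PSL(2,\Rb)^2$ and $\PSL(2,\Rb)^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study random walks on cocompact lattices in $\PSL(2,\Rb)^r$ whose step distribution is finitely supported and generates the lattice as a semigroup. When $r=2$ or $3$, we prove that the stationary measure on the Furstenberg boundary is singular to Lebesgue measure. When $r=2$ and the lattice is irreducible, we prove that its dimension is less than two. No symmetry of the step distribution is assumed. The proof shows that in these ranks absolute continuity forces positive Sobolev regularity, for the walk or for its reverse, and that such regularity is impossible in every rank.
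\end{abstract}

\maketitle

\section{Introduction}

Let $\Gsf$ be a connected semisimple Lie group with finite center and no compact factors, and let $\Fc$ be its Furstenberg boundary. Let $\m$ be a probability measure whose support generates a Zariski dense discrete subgroup $\Ga<\Gsf$. The random walk driven by $\m$ converges to a random point of $\Fc$, whose law $\nu$ is the unique \emph{$\m$-stationary measure}. The following problem goes back to Kaimanovich--Le Prince \cite{KP}.

\begin{conjecture}[Singularity conjecture]\label{conj}
For finitely supported $\m$, the measure $\nu$ and the Lebesgue measure on $\Fc$ are mutually singular.
\end{conjecture}

In higher rank, Kim--Zimmer \cite{KZ} proved this when $\Gsf$ has property (T) and $\Ga$ has infinite covolume; see also \cite{LTV}. Their method uses a gap in the growth of $\Ga$, so it does not apply to lattices. To our knowledge, there is no irreducible cocompact lattice of higher rank for which the conjecture was known, even for symmetric $\m$.

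We prove it for the cocompact lattices in products of two or three copies of $\PSL(2,\Rb)$. Call $\m$ \emph{admissible} if its support generates $\Ga$ as a semigroup.

\begin{theorem}\label{thm:main}
Suppose $r\in\{2,3\}$ and $\Ga<\PSL(2,\Rb)^r$ is a cocompact lattice. If $\m$ is a finitely supported admissible probability measure on $\Ga$, then $\nu$ is singular to the Lebesgue measure on $\Fc=\mathbb{P}^1(\Rb)^r$.
\end{theorem}

Let $h_\m=\lim H(\m^n)/n$ be the asymptotic entropy, where $\m^n$ is the $n$-th convolution power. Let $\lambda_i$ be the drift of the walk in the $i$-th hyperbolic plane. In rank two we obtain a stronger conclusion.

\begin{theorem}\label{thm:drop}
Suppose in addition that $r=2$ and $\Ga$ is irreducible. Then
$$h_\m<\lambda_1+\lambda_2,$$
and $\nu$ is carried by a set of Hausdorff dimension less than $2$.
\end{theorem}

\begin{remark} \
\begin{enumerate}
\item For cocompact lattices in $\PSL(2,\Rb)$, the conjecture was recently proved by B\'enard \cite{Benard} and, for admissible $\m$, by Kosenko--Tiozzo \cite{KT}. Bogachev \cite{Bog} extended the latter proof to cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup. The study of non-uniform Fuchsian lattices goes back to Guivarc'h--Le Jan \cite{GL}.
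\item Finite support cannot be dropped, by work of Furstenberg \cite{Fur} and Lyons--Sullivan \cite{LS}. Discreteness cannot be dropped from the conjecture either; see for instance Bourgain \cite{Bou}.
\item We do not decide the conjecture for $r\ge4$, for simple groups of higher rank, or for measures which generate $\Ga$ only as a group.
\end{enumerate}
\end{remark}

\subsection{Sobolev regularity of stationary measures}
Theorems \ref{thm:main} and \ref{thm:drop} follow from two results on regularity. Let $\check\nu$ be the stationary measure of the reversed distribution $\check\m(\ga)=\m(\ga^{-1})$, and let $H^\eps(\Fc)$ be the $L^2$-Sobolev space of order $\eps$. In both results, $\Ga<\PSL(2,\Rb)^r$ is an irreducible cocompact lattice and $\m$ is finitely supported and admissible.

\begin{theorem}\label{thm:regular}
Suppose that $r\in\{2,3\}$ and $\nu$ is not singular, or that $r=2$ and $h_\m\ge\lambda_1+\lambda_2$. Then $\nu$ or $\check\nu$ has a density in $H^\eps(\Fc)$ for some $\eps>0$.
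\end{theorem}

\begin{theorem}\label{thm:irregular}
For every $r\ge2$ and $\eps>0$, the measure $\nu$ has no density in $H^\eps(\Fc)$.
\end{theorem}

\subsection{Outline of the proof}
A bi-infinite sample path follows a flat. It moves ballistically in one direction and diffusively in the other $r-1$. Given $\psi$ of mean zero on $\Ga\backslash\Gsf$, we show that the expected value of $\psi$ on the flat decays exponentially away from the path. So the path produces a well-defined excess $\beta_\psi(0)$ of $\psi$ per unit time. When $r\le3$, a non-zero excess can be detected from the limit point, and this forces singularity. The statistic we use is modeled on those for detecting a trail in a random scenery \cite{ACHZ,BP}. The same restriction on the dimension appears for directed polymers \cite{CH,CSY}.

The number $\beta_\psi(0)$ is one value of a holomorphic function $\beta_\psi$. If all excesses vanish, then testing on products of two distant functions gives $\beta_\psi\check\beta_{\check\psi}=0$ on a complex hypersurface, where $\check\beta$ refers to the reversed walk. A compactness argument turns the vanishing of one factor into Theorem \ref{thm:regular}. These steps rest on a regularity result for the marginals of $\nu$, which we deduce from a spectral gap in the spirit of \cite{Bou}.

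For Theorem \ref{thm:irregular} we use the idea of Kosenko--Tiozzo \cite{KT} that a finitely supported walk must cross a wall, together with Bogachev's use of von Neumann dimension \cite{Bog}. Our walls have the form $(\text{geodesic})\times(\mathbb{H}^2)^{r-1}$. They do not have cocompact stabilizers in $\Ga$, so we choose them at random. They also reach the boundary of the other factors, where the natural function spaces carry no suitable dimension. We produce one by twisting with a representation of an auxiliary surface group. This costs an arbitrarily small number of derivatives.

\section{Lattices and random walks}

Until the last section, $\Gsf=\prod_{i=1}^r\Gsf_i$ with $\Gsf_i=\PSL(2,\Rb)$ and $r\ge2$, the lattice $\Ga$ is irreducible and cocompact, and $\m$ is finitely supported and admissible. The positive constants $c,C$ and those implied by $\ll$ may change from line to line. They depend on $\Ga$, $\m$, and on previously fixed parameters.

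\subsection{Cocycles and frames}
Write $\Tb=\mathbb{P}^1(\Rb)=\Rb/\pi\Zb$ and $\Fc=\Tb^r$, with its Lebesgue probability measure $\Leb$. For $a,y\in\Rb^r$ put
$$e^a=\begin{pmatrix}e^{a_i/2}&0\\0&e^{-a_i/2}\end{pmatrix}_{i},\qquad u(y)=\begin{pmatrix}1&0\\y_i&1\end{pmatrix}_{i},\qquad \tau(a)=\sum_i a_i .$$
Let $u_i(\cdot)$ be the $i$-th one-parameter subgroup of $u(\cdot)$, with generator $U_i$. Then $e^{-a}u_i(y)e^a=u_i(e^{a_i}y)$.

Given a Cartan decomposition $g=ke^{\kappa(g)}l$, put $\xi(g)=k[e_1]$ and $\eta(g)=l^{-1}[e_2]$. Here $\kappa_i(g)=\dist(o,g_io)$ in $\mathbb{H}^2$. The Iwasawa cocycle and the Gromov product are
$$B_i(g,\xi)=2\log\frac{|g_iv|}{|v|}\quad(0\ne v\in\xi_i),\qquad \delta_i(\eta,\xi)=-2\log|\sin(\eta_i-\xi_i)|.$$
The derivative of $g_i$ at $\xi_i$ is $e^{-B_i(g,\xi)}$. With $\kappa=\kappa(g)$ and $\delta=\delta(\eta(g),\xi)$, we have $e^{B_i}=e^{\kappa_i-\delta_i}+e^{-\kappa_i}(1-e^{-\delta_i})$, and
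\begin{equation}\label{eq:cartan}
0\le\kappa_i-B_i(g,\xi)\le\delta_i,\qquad |B(g,\xi)-\kappa+\delta|+\dist(g\xi,\xi(g))\ll e^{|\delta|-\min_i\kappa_i}.
\end{equation}

If $\eta_i\ne\xi_i$ for all $i$, let $\fr(\eta,\xi)\in\Gsf$ be the element whose first columns lie in $\xi$ and whose second columns are unit vectors in $\eta$. Thus $\fr(\eta,\xi)=k_\eta u(y)$, where $k_\eta$ is a rotation and $y_i=\cot(\eta_i-\xi_i)$. Let $\iota$ be the rotation matrix of angle $\pi/2$ in each factor. Then
\begin{equation}\label{eq:frame}
g\,\fr(\eta,\xi)=\fr(g\eta,g\xi)e^{-B(g,\eta)},\qquad \fr(\xi,\eta)=\fr(\eta,\xi)e^{-\delta(\eta,\xi)}\iota,
\end{equation}
and in the $i$-th factor
\begin{equation}\label{eq:deriv}
\fr^{-1}\partial_{\xi_i}\fr=(1+y_i^2)U_i,\qquad \fr^{-1}\partial_{\eta_i}\fr=\begin{pmatrix}-y_i&-1\\0&y_i\end{pmatrix}.
\end{equation}
To remove the singularities of $\fr$ we use the cutoffs $\rho_l(\eta,\xi)=\prod_i\rho(e^l\sin(\eta_i-\xi_i))$. Here $\rho:\Rb\to[0,1]$ is smooth and even, vanishes near $0$, and equals $1$ outside $[-1,1]$.

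The \emph{discrepancy} of a bounded function $h$ on $\Fc$ is
$$\disc(h)=\sup_Q\Big|\int_Q h\,d\Leb\Big|,$$
where $Q$ ranges over products of arcs. Integration by parts gives $\disc(\omega h)\ll_\omega\disc(h)$ for smooth $\omega$, and hence $\disc(h\circ g)\ll_g\disc(h)$ for $g\in\Gsf$.

\subsection{Mixing}
Let $X=\Ga\backslash\Gsf$, with Haar measure of total mass one. For $F\in C_c(\Gsf)$ write $\Per F(\Ga g)=\sum_\ga F(\ga g)$. The representation $L^2_0(X)$ has a strong spectral gap \cite{KS}. We use the following standard consequences, in which $\norm{\psi}$ is a $C^d$ norm of fixed large order.
\begin{itemize}
\item[(M1)] Averaging over a ball $\{g\in \Gsf_j:\kappa_j(g)\le R\}$ of volume $V$ has norm $\ll V^{-c}$ on $L^2_0(X)$.
\item[(M2)] $|\int\psi(x)\psi'(xg)\,dx-\int\psi\int\psi'|\ll e^{-c|\kappa(g)|}\norm{\psi}\norm{\psi'}$. The same holds for $q$ functions translated by $g_1,\dots,g_q$, with $\min_{i\ne j}|\kappa(g_i^{-1}g_j)|$ in the exponent and with the constants and $d$ depending on $q$ \cite[Theorem 1.1]{BEG}.
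\item[(M3)] $|\frac1L\int_0^L\psi(xu_i(y))\,dy-\int\psi|\ll L^{-c}\norm{\psi}$ for all $x\in X$ and all $i$. This follows from (M2) by thickening \cite{KM}, since $X$ is compact.
\end{itemize}

\subsection{Random walks}
Let $(s_k)_{k\in\Zb}$ be independent with law $\m$, and put $w_n=s_1\cdots s_n$. Let $\xi^k$ be the limit point of $s_{k+1}s_{k+2}\cdots$ and $\eta^k$ that of $s_k^{-1}s_{k-1}^{-1}\cdots$. They are independent, with laws $\nu$ and $\check\nu$. For $k\ge0$ put
$$\sigma_k=B(w_k^{-1},\eta^0),\qquad x_k=\Ga\fr(\eta^k,\xi^k).$$
By \eqref{eq:frame}, $x_k=x_0e^{\sigma_k}$. The \emph{past at time $k$} is the $\sigma$-algebra generated by the $s_j$ with $j\le k$. It determines $\sigma_k$ and $\eta^k$.

We use the following classical facts, due to Furstenberg, Guivarc'h, Raugi, Le Page and Gol'dshe\u\i d--Margulis; see \cite[Chapters 10--14]{BQ}. All coordinates of $\lambda=(\lambda_i)$ are positive.
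\begin{itemize}
\item[(R1)] For $\eps>0$, the events $|\kappa(w_n)-n\lambda|\ge\eps n$, $|B(w_n,\xi)-n\lambda|\ge\eps n$ and $|\delta(\eta(w_n),\xi)|\ge\eps n$ have probability $\ll e^{-cn}$, uniformly in $\xi$.
\item[(R2)] $\nu\{\xi:\dist(\xi_i,\zeta)\le\varrho\}\ll\varrho^c$, uniformly in $\zeta\in\Tb$.
\item[(R3)] Let $P_\theta h(\xi)=\sum_s\m(s)e^{\theta\cdot B(s,\xi)}h(s\xi)$. For every small $\alpha>0$ and all $\theta\in\Cb^r$ near $0$, we have in $C^\alpha(\Fc)$
$$P_\theta^nh=\La(\theta)^n\ip{\nu_\theta,h}\,\mathsf{e}_\theta+O(e^{-cn}\norm{h}_{C^\alpha}).$$
Here $\La(\theta)$, $\mathsf{e}_\theta\in C^\alpha$ and $\nu_\theta\in(C^\alpha)^*$ are holomorphic in $\theta$, with $\ip{\nu_\theta,1}=1$, $\nu_0=\nu$, $\mathsf{e}_0=1$, $\La(0)=1$ and $\nabla\La(0)=\lambda$.
\end{itemize}
The same holds for $\check\m$, with the same $\lambda$. We mark its objects with a check. Solving the Poisson equation for $\check P_0$ shows that $\sigma_k-k\lambda$ is, up to a bounded error, a martingale with bounded increments.

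We will decrease $\alpha$ and the neighborhood of $\theta=0$ finitely many times. Integrating (R3) against $\nu$ gives $|\ip{\nu_\theta,h}|\ll e^{C|\theta|n}(\norm{h}_{L^1(\nu)}+e^{-cn}\norm{h}_{C^\alpha})$. Optimizing in $n$, we get for each $\eps>0$ and all $\theta$ small in terms of $\eps$
\begin{equation}\label{eq:interp}
|\ip{\nu_\theta,h}|\ll\norm{h}_{L^1(\nu)}^{1-\eps}\norm{h}_{C^\alpha}^{\eps}.
\end{equation}

For small real $\theta$, \eqref{eq:cartan} and (R2) give $\int e^{\theta\cdot B(g,\xi)}d\nu(\xi)\asymp e^{\theta\cdot\kappa(g)}$. Hence
\begin{equation}\label{eq:moment}
\Eb\, e^{\theta\cdot\kappa(w_n)}\asymp\La(\theta)^n .
\end{equation}
As $\kappa(g^{-1})=\kappa(g)$, it follows that $\check\La=\La$. Let $\mathbf{1}=(1,\dots,1)$. Near $0$, the hypersurface $\Sc=\{\La=1\}$ is parametrized by
$$z\mapsto z+p(z)\mathbf{1},$$
where $z$ ranges over a ball in $(\ker\tau)\otimes\Cb$, and $p$ is holomorphic and real on real points.

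\section{Partial regularity under maximal entropy}

We say that $\m$ has \emph{maximal entropy} if $h_\m\ge\tau(\lambda)$. This condition is the same for $\m$ and $\check\m$.

\begin{lemma}\label{lem:entropy}
If $\nu$ is not singular, then it is absolutely continuous and $\m$ has maximal entropy.
\end{lemma}

\begin{proof}
The absolutely continuous part of $\nu$ is stationary, so $\nu=f\Leb$ by uniqueness. Since $\nu\ge\m^n(\ga)\ga_*\nu$ and $\xi^0=w_n\xi^n$, almost surely
$$-\log\m^n(w_n)\ge\tau(B(w_n,\xi^n))+\log f(\xi^n)-\log f(\xi^0).$$
After division by $n$, the right side tends to $\tau(\lambda)$ in probability. The left side is non-negative and has expectation $H(\m^n)$.
\end{proof}

\emph{From here to the end of Section \ref{sec:regular} we assume that $\m$ has maximal entropy.} The next proposition says that $\nu_\theta$ can be paired with functions that are regular in only one variable. It applies to $\check\nu_\theta$ as well.

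\begin{proposition}\label{prop:partial}
Let $\theta$ be small, $1\le j\le r$, $\zeta\in\Tb$ and $t\ge0$. If a Lipschitz function $h$ on $\Fc$ satisfies
$$|h|\le1,\qquad|\partial_jh(\xi)|\le\dist(\xi_j,\zeta)^{-2},\qquad\disc(h)\le e^{-t},$$
then $|\ip{\nu_\theta,h}|\ll e^{-ct}$. The constants do not depend on $\theta,\zeta,t$ or $h$.
\end{proposition}

\subsection{Flattening}

\begin{lemma}\label{lem:flat}
For each $\eps>0$ there are measures $\m'_n\le\m^n$ of mass $1-O(e^{-cn})$, supported on $\{|\kappa-n\lambda|\le\eps n\}$, such that $\m_n'(\ga)\ll e^{-(\tau(\lambda)-\eps)n}$ for all $\ga$.
\end{lemma}

\begin{proof}
Fix a large $\ell$. We may assume $n=k\ell$. Put $z_p=w_{p\ell}$, $\ga_p=z_{p-1}^{-1}z_p$, and
$$d_p=\tau\big(\kappa(z_{p-1})+\kappa(\ga_p)-\kappa(z_p)\big)\in[0,C\ell].$$
Then $\sum_{p\le k}d_p=\sum_p\tau(\kappa(\ga_p))-\tau(\kappa(w_n))$. By Cram\'er's theorem, (R1) and maximal entropy, outside an event of probability $O(e^{-cn})$ we have
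$$\sum_pd_p\le\eps n,\qquad\prod_p\m^\ell(\ga_p)\le e^{-(\tau(\lambda)-\eps)n},\qquad|\kappa(w_n)-n\lambda|\le\eps n .$$
Let $\m_n'$ be the law of $w_n$ restricted to these paths.

We count the sequences $(z_p)$ with a given $z_k$, going backwards. In each factor, $z_{p-1}o$ is within $d_p+O(1)$ of the segment $[o,z_po]$ and within $C\ell$ of $z_po$. Given $z_p$ and $\lceil d_p\rceil$, this leaves $O(\ell^re^{Cd_p})$ choices. So there are at most $(C\ell^{r+1})^ke^{C\eps n}\le e^{2C\eps n}$ sequences if $\ell$ is large. As $C$ does not depend on $\eps$, the lemma follows after renaming $\eps$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Given $c_1,C_1>0$, there is $c>0$ with the following property. If $0\le h\le1$ is $e^{C_1T}$-Lipschitz and $\int h\,d\Leb\le e^{-c_1T}$, then $\int h\,d\nu\ll e^{-cT}$.
\end{lemma}

\begin{proof}
Let $n=\lceil C_2T\rceil$ with $C_2$ large. Stationarity, \eqref{eq:cartan} and (R2) give $\int h\,d\nu\le\sum_\ga\m'_n(\ga)h(\xi(\ga))+O(e^{-cT})$. Right multiplication of $\ga$ by an element close to the identity changes $h(\xi(\ga))$ by $O(e^{-c_1T})$. Comparing the sum with a Haar integral, we bound it by $O(e^{C\eps n-c_1T})$. Now take $\eps$ small.
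\end{proof}

\subsection{A consequence of the spectral gap}
Fix $j$ and write $\Gsf=\Gsf_j\times\Gsf'$, $\Fc=\Tb\times\Fc'$ and $g=(g_j,g')$.

\begin{lemma}\label{lem:hecke}
There are $c_0,C_0>0$ such that the following holds. Let $m\ge1$ and $m\lambda_i\le R_i\le m(\lambda_i+1)$ for all $i$. Let $\varphi,q$ be functions on $\Fc'$ bounded by $1$, where $\varphi$ has only frequencies of size at least $e^{C_0m}$. Then
$$\sum_{\ga:\ \kappa_i(\ga)\le R_i\ \forall i}\Big|\int_{\Fc'}\varphi(\ga'\xi)q(\xi)\,d\xi\Big|\ll e^{\tau(R)-c_0m}.$$
\end{lemma}

\begin{proof}
Let $p_1$ be the indicator function of the ball of radius $R_j+1$ in $\Gsf_j$, and let $V\asymp e^{R_j}$ be its volume. Let $p_0$ be a smooth radial probability density on the unit ball of $\Gsf_j$. Fix a bump function $p'$ on $\Gsf'$ which equals $1$ on the unit ball. The range of $\ga'$ is covered by $O(e^{\tau(R)-R_j})$ unit balls. For the center $g_0$ of one of them, put $\omega(g)=p'(g_0^{-1}g')(p_0*p_1)(g_j)$. Since $\sum_\ga\omega(\ga)\ll V$, by the Cauchy--Schwarz inequality it suffices to prove
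$$I:=\iint\Big|\sum_\ga\omega(\ga)\varphi(\ga'\xi)\overline{\varphi(\ga'\zeta)}\Big|\,d\xi\,d\zeta\ll Ve^{-cm}.$$

Let $F_{\xi,\zeta}(g)=\omega(g)\varphi(g'\xi)\overline{\varphi(g'\zeta)}$. For $v$ in the $\varrho$-ball about the identity of $\Gsf$, substitute $(v'\xi,v'\zeta)$ for $(\xi,\zeta)$ and replace $\omega(\ga)$ by $\omega(\ga v)$. Averaging over $v$ gives
$$I\ll\varrho V+\varrho^{-C}\iint\norm{\Per F_{\xi,\zeta}}_{L^2(X)}d\xi\,d\zeta .$$
The function $\Per F_{\xi,\zeta}$ is the convolution with $p_1$ of a uniformly bounded function on $X$. By (M1), its norm is $\ll V^{1-c}+|\int F_{\xi,\zeta}|$.

Outside a set of pairs of measure $O(e^{-m})$, we have $\dist(\xi_i,\zeta_i)\ge e^{-m}$ for all $i$. For such a pair, the image of $p'(g_0^{-1}g')dg'$ under $g'\mapsto(g'\xi,g'\zeta)$ has a density of $C^1$ norm $\ll e^{Cm}$. Hence $|\int F_{\xi,\zeta}|\ll Ve^{-m}$ if $C_0$ is large. Taking $\varrho=e^{-c'm}$ with $c'$ small finishes the proof.
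\end{proof}

Let $\Delta_T$, $T\ge0$, be smooth Littlewood--Paley projections to the frequencies of size about $e^T$ in the variables of $\Fc'$.

\begin{lemma}\label{lem:LP}
If $|h|\le1$, $|\partial_jh|\le1$ and $\theta$ is small, then $|\ip{\nu_\theta,\Delta_Th}|\ll e^{-cT}$.
\end{lemma}

\begin{proof}
Put $h_T=\Delta_Th$ and $m=\lfloor T/2C_0\rfloor$. We have $\ip{\nu_\theta,h_T}=\La(\theta)^{-m}\ip{\nu_\theta,P_\theta^mh_T}$. The function $P_\theta^mh_T$ is $O(e^{C|\theta|m})$ and is $O(e^{CT})$-Lipschitz. By \eqref{eq:interp} and Lemma \ref{lem:transfer}, it is enough to show that
$$\norm{P_\theta^mh_T}_{L^1(\Leb)}\ll e^{C|\theta|m-cm}.$$

Fix a small $\eps$ and replace $\m^m$ by $\m_m'$. Divide its support into $O(e^{C\eps m})$ classes, in each of which $\eta(\ga)$ and $\xi_j(\ga)$ are within $e^{-\eps m}$ of fixed points $\eta_*$ and $\zeta_*$. For each class, discard the $\xi$ with $\dist(\xi_i,\eta_{*,i})\le e^{-\eps m/2}$ for some $i$. By \eqref{eq:cartan}, the remaining $\xi$ satisfy
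$$e^{\theta\cdot B(\ga,\xi)}h_T(\ga\xi)=e^{\theta\cdot\kappa(\ga)}e^{-\theta\cdot\delta(\eta_*,\xi)}h_T(\zeta_*,\ga'\xi')+O(e^{C|\theta|m-\eps m/2}).$$
All errors so far are acceptable. Pair the main term with a function bounded by $1$, integrate out $\xi_j$, and apply Lemma \ref{lem:hecke} with $R=m(\lambda+\eps\mathbf{1})$ in each class. Using the bound on $\m'_m(\ga)$, we get a total of $O(e^{C|\theta|m+C\eps m-c_0m})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:partial}]
Use a partition of unity in $\xi_j$ to write $h=\sum_{l\ge0}h_l$, where $h_l$ is supported on $\dist(\xi_j,\zeta)\asymp e^{-l}$. By \eqref{eq:interp} and (R2), we may pair this series with $\nu_\theta$ termwise. We have $|\partial_jh_l|\ll e^{2l}$ and $\disc(h_l)\ll e^{-t}$.

Put $T_l=C_1l+t/2r$ with $C_1$ large. By Lemma \ref{lem:LP},
$$\sum_{T>T_l}|\ip{\nu_\theta,\Delta_Th_l}|\ll e^{-l-ct}.$$
The remainder $h_l^\flat=\sum_{T\le T_l}\Delta_Th_l$ is bounded, is $O(e^{T_l})$-Lipschitz, and has discrepancy $O(e^{-t})$. Integrating it over a small cube gives $\norm{h_l^\flat}_\infty^{r+1}\ll e^{rT_l-t}=e^{rC_1l-t/2}$. Its support has $\nu$-measure $O(e^{-cl})$. Hence $\norm{h_l^\flat}_{L^1(\nu)}\ll e^{-c(l+t)}$, and \eqref{eq:interp} gives $|\ip{\nu_\theta,h_l^\flat}|\ll e^{-c(l+t)}$. Now sum over $l$.
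\end{proof}

\section{The excess of a test function}

\subsection{Decay away from the path}
For $\psi\in C^\infty(X)$ define
$$\Phi_\psi(\eta,a)=\int\psi(\Ga\fr(\eta,\xi)e^a)\,d\nu(\xi).$$
If $k$ is a stopping time, the conditional expectation of $\psi(x_0e^a)$ given the past at time $k$ is $\Phi_\psi(\eta^k,a-\sigma_k)$.

Fix a closed cone $\Cc\subset(0,\infty)^r\cup\{0\}$ with $\lambda$ in its interior, and a small $c_1>0$. We call $\psi$ \emph{$K$-tame} if $|\psi|$ and all $|U_i\psi|$ are at most $K$, and all averages $\frac1L\int_0^L\psi(xu_i(y))\,dy$ are at most $KL^{-c_1}$ in absolute value.

\begin{lemma}\label{lem:tame} \
\begin{enumerate}
\item If $\int\psi=0$, then $\psi$ is $O(\norm{\psi})$-tame.
\item If $\psi,\psi'$ have mean zero, then $\psi\cdot\psi'(\cdot\,e^{-a})$ minus its mean is $O_{\psi,\psi'}(1)$-tame, uniformly in $a\in\Cc$.
\item If $\psi$ is $K$-tame, then $\xi\mapsto\psi(\Ga\fr(\eta,\xi)e^b)$ has discrepancy $\ll Ke^{-c\max_ib_i}$ for all $\eta$ and $b$.
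\item If $\psi$ is $K$-tame and $|\tau(b)|\ll1$, then $|\Phi_\psi(\eta,b)|\ll Ke^{-c|b|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is (M3). In (2), the $U_i$-derivative of the second factor is $O(e^{-a_i})$, and the mean is $O(e^{-c|a|})$. For $L\le e^{a_i/2}$, freeze the second factor and apply (M3) to the first. For larger $L$, subdivision gives the bound $O(e^{-c|a|})$, while (M3) applied to the product gives $O(e^{C|a|}L^{-c})$. The smaller of these is $O(L^{-c_1})$.

In (3), the function is $\psi(\Ga k_\eta e^bu((e^{b_i}y_i)_i))$. Its integral in $y_i$ over an interval of length at most $1$ is at most $Ke^{-c_1b_i}$. Since $d\xi_i=dy_i/(1+y_i^2)$, the claim follows by integration by parts.

In (4) we may assume $|b|$ is large. Then $\max_ib_i\gg|b|$, and $b_j\le0$ for some $j$. By \eqref{eq:deriv}, the $\xi_j$-derivative is $\ll K\dist(\xi_j,\eta_j)^{-2}$. Multiply by $\rho_l$, apply Proposition \ref{prop:partial} with $\theta=0$, and let $l\to\infty$.
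\end{proof}

Fix a smooth $\chi:\Rb\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
$$J(s,\eta,b)=\chi(\tau(b))-\chi(\tau(b-B(s^{-1},\eta))),\qquad J_k(b)=J(s_{k+1},\eta^k,b).$$
These functions vanish unless $b$ lies in a fixed slab $|\tau(b)|\le C$. By telescoping,
\begin{equation}\label{eq:telescope}
\sum_{k\ge0}J_k(a-\sigma_k)=\chi(\tau(a)).
\end{equation}
For $\psi$ of mean zero, define
\begin{equation}\label{eq:Z}
Z_b(\eta)=\sum_s\m(s)J(s,\eta,b)\int\psi(\Ga\fr(\eta,\xi)e^b)\,ds_*\nu(\xi).
\end{equation}
Then $Z_b(\eta^k)$ is the conditional expectation of $J_k(b)\psi(x_ke^b)$ given the past at time $k$. The integral in \eqref{eq:Z} equals $\Phi_\psi(s^{-1}\eta,b-B(s^{-1},\eta))$, so
\begin{equation}\label{eq:Zdecay}
|Z_b|\ll Ke^{-c|b|}\quad\text{if $\psi$ is $K$-tame.}
\end{equation}

Let $Z_{b,l}$ be obtained by inserting $\rho_l$ in \eqref{eq:Z}. By (R2) and \eqref{eq:deriv}, the difference $Z_{b,l+1}-Z_{b,l}$ is $O_\psi(e^{-cl})$ and is $O_\psi(e^{l+|b|})$-Lipschitz. So for small $\alpha$ we have $Z_{b,l}\to Z_b$ in $C^\alpha$. Interpolating with \eqref{eq:Zdecay} and decreasing $\alpha$, we get $\norm{Z_b}_{C^\alpha}\ll_\psi e^{-c|b|}$. Therefore
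$$Z^\theta=\int e^{\theta\cdot b}Z_b\,db\in C^\alpha\qquad\text{and}\qquad\beta_\psi(\theta)=\ip{\check\nu_\theta,Z^\theta}$$
are holomorphic on a neighborhood of $0$ which does not depend on $\psi$. We call $\beta_\psi(0)$ the \emph{excess} of $\psi$.

\subsection{Vanishing of the excess}
This is the only place where the bound on $r$ is used.

\begin{proposition}\label{prop:vanish}
Under either hypothesis of Theorem \ref{thm:regular}, $\beta_\psi(0)=0$ for every $\psi\in C^\infty(X)$ of mean zero.
\end{proposition}

Fix a real $\psi$ of mean zero. Let $W\ge0$ be a bump function on $(1,2)\times\ker\tau$ which equals $1$ on the product of $[4/3,5/3]$ with a large ball. For $v\in\ker\tau$ put $W_n(t\lambda+v)=W(t/n,v/\sqrt n)$, and let
$$S_n(x)=\frac1n\int W_n(a)\psi(xe^a)\,da .$$
The support of $W_n$ has volume $\asymp n^{(r+1)/2}$.

\begin{lemma}\label{lem:moments}
We have $\Eb S_n(x_0)=p_n\beta_\psi(0)+o(1)$, where $p_n\asymp1$ for large $n$. If $r\le3$, then $\Eb S_n(x_0)^2\ll1$.
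\end{lemma}

\begin{proof}
By \eqref{eq:telescope},
$$\Eb S_n(x_0)=\frac1n\sum_{k\ge0}\int\Eb[W_n(\sigma_k+b)Z_b(\eta^k)]\,db .$$
By (R1), the terms with $k\notin[n/2,3n]$ contribute $o(1)$. For fixed $m$, replacing $W_n(\sigma_k+b)$ by $W_n(\sigma_{k-m})$ also costs $o(1)$, by \eqref{eq:Zdecay}. Now condition on the past at time $k-m$, and use $\check P_0^mZ^0=\beta_\psi(0)+O(e^{-cm})$. This gives the first claim with $p_n=\frac1n\sum_k\Eb W_n(\sigma_k)$, and $p_n\asymp1$ by Chebyshev's inequality.

For the second claim, let $k(a)$ be the first $k\ge0$ with $\tau(\sigma_k)\ge\tau(a)$. For $T=1,2,4,\dots$, let $E_T(a)$ be the event $T\le1+|a-\sigma_{k(a)}|<2T$. Put $V_T=\int W_n(a)1_{E_T(a)}\,da$. Then $V_T\ll nT^{r-1}$ always. If $T\ge C\sqrt n$ and $W_n(a)\ne0$, optional stopping gives $\Pb(E_T(a))\ll n/T^2$. As $r\le3$, we obtain
$$\Eb V_T\ll n\min(T^2,n^2/T^2).$$

Tile $\Rb^r$ by cubes of diameter $\eps T$. Color them with $O(1)$ colors so that distinct cubes of one color are at least $C_1T$ apart. Here $\eps$ is small and $C_1$ is large. Let $Y$ be the integral of $\frac1nW_n(a)1_{E_T(a)}\psi(x_0e^a)$ over one color. Expand $\Eb Y^2$ as an integral over pairs $a,a'$ with $\tau(a)\le\tau(a')$.

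Suppose $|a'-a|\le\eps T$ or $a'-a\in\Cc$. Condition on the past at time $k(a')$, which determines both $E_T(a)$ and $E_T(a')$. By Lemma \ref{lem:tame} and (M2), the conditional expectation of $\psi(x_0e^a)\psi(x_0e^{a'})$ is $\ll e^{-cT}+e^{-c|a'-a|}$.

Otherwise $|a'-a|\ge C_1T$ and $a'-a\notin\Cc$. If both events occur, then $\sigma_{k(a')}-\sigma_{k(a)}=a'-a+O(T)$. By (R1), this has probability $\ll e^{-c|a'-a|}$ given the past at time $k(a)$.

Altogether $\Eb Y^2\ll n^{-2}(e^{-cT}\Eb V_T^2+\Eb V_T)$, so
$$(\Eb Y^2)^{1/2}\ll e^{-cT}+\min(T/\sqrt n,\sqrt n/T).$$
The sum over the colors and over $T$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
We first explain how to pass from $X$ to $\Fc$. Let $S$ be a sum of distinct functions $S_n$, and put $S^*(x)=\sup_{|v|\le1}|S(xe^v)|$. Right translation by a bounded upper unipotent element changes $S_n$ by $O(e^{-cn})$. By the local product structure of $\Gsf$, for every $\eta$, $R$ and $A>0$,
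\begin{equation}\label{eq:leaf}
\Leb\{\xi:|\delta(\eta,\xi)|\le R,\ |S(\Ga\fr(\eta,\xi))|\ge A+Ce^{-cn_0}\}\ll_R\operatorname{Vol}\{S^*\ge A\},
\end{equation}
where $n_0$ is the least index in the sum. By the Sobolev inequality in $v$, the moments of $S^*$ are controlled by those of $S$ and of the same sums formed with derivatives of $\psi$.

\emph{Case 1: $r\le3$ and $\nu$ is not singular.} Let $S=\sum_{j\le m}S_{2^j}$. The functions $W_{2^j}$ have disjoint supports, so (M2) gives
$$\int_X(S^*)^2\ll\sum_{j\le m}2^{j(r-3)/2}\le m.$$
By \eqref{eq:leaf}, for each $\eta$ the function $S(\Ga\fr(\eta,\cdot))/m$ tends to $0$ in Lebesgue measure. Since $\nu$ is absolutely continuous, $S(x_0)/m\to0$ in probability. By Lemma \ref{lem:moments}, these variables are bounded in $L^2$, so their expectations tend to $0$. The same lemma now gives $\beta_\psi(0)=0$.

\emph{Case 2: $r=2$ and $\m$ has maximal entropy.} Suppose $\beta_\psi(0)\ne0$. By Lemma \ref{lem:moments} and the Paley--Zygmund inequality, there are $p,A,R>0$ such that for each large $n$ some $\eta$ satisfies
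$$\nu\{\xi:|\delta(\eta,\xi)|\le R-1,\ |S_n(\Ga\fr(\eta,\xi))|\ge3A\}\ge2p .$$
Let $E$ be the larger set defined by $R$ and $2A$.

Fix an integer $q$ and expand $\int_XS_n^{2q}$ as an integral over $2q$-tuples. A tuple in which some point is at distance at least $C\log n$ from all others is negligible. To see this, group the points into well separated clusters by the pigeonhole principle, and apply (M2) to the clusters. The remaining tuples have volume $\ll n^{3q/2}(\log n)^{4q}$. So $\int_X(S_n^*)^{2q}\ll_qn^{-q/3}$, and $\Leb(E)\ll_qn^{-q/3}$ by \eqref{eq:leaf}.

The function $S_n$ is $e^{Cn}$-Lipschitz. Let $m=C_1n$ with $C_1$ a large integer. With probability at least $p$, the element $w_m$ satisfies $\min_i\kappa_i(w_m)\ge2cm$, and $E$ contains the $e^{-cm}$-ball about $\xi(w_m)$. There are $O(e^{\tau(a)})$ elements of $\Ga$ with Cartan projection in a unit square about $a$, and only $O(\Leb(E)e^{\tau(a)})$ of them have these two properties. Hence
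$$H(\m^m)\le\Eb\,\tau(\kappa(w_m))+2\log m-\tfrac{pq}3\log n+O_q(1).$$
Since $\Eb B(w_m,\xi^m)=m\lambda$, \eqref{eq:cartan} and (R2) give $\Eb\kappa(w_m)=m\lambda+O(1)$. By subadditivity, $H(\m^m)\ge mh_\m\ge m\tau(\lambda)$. This is a contradiction when $pq>6$ and $n$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:regular}}\label{sec:regular}

The theorem follows from Lemma \ref{lem:entropy}, Proposition \ref{prop:vanish}, and the two propositions of this section. The second of these is applied to $\m$ or to $\check\m$.

\subsection{A dichotomy}

\begin{proposition}\label{prop:dichotomy}
Suppose that all excesses $\beta_\psi(0)$ vanish. Then either every $\beta_\psi$ vanishes on $\Sc$, or every $\check\beta_\psi$ does.
\end{proposition}

We need the following estimate.

\begin{lemma}\label{lem:factor}
For small real $\theta$ and $h,\check h\in C^\alpha$,
$$\Eb\big[e^{\theta\cdot\kappa(w_k)}h(\eta(w_k))\check h(\xi(w_k))\big]=\ip{\check\nu_\theta,h}\ip{\nu_\theta,\check h}\,\Eb e^{\theta\cdot\kappa(w_k)}+O(e^{-ck}\norm{h}_{C^\alpha}\|\check h\|_{C^\alpha}).$$
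\end{lemma}

\begin{proof}
By bilinearity and the symmetry between $\m$ and $\check\m$, we may assume $\ip{\check\nu_\theta,h}=0$. Write $w_k=vv'$, where $v'$ consists of the last $k'=\lfloor k/2\rfloor$ steps. By (R1) and \eqref{eq:cartan}, outside an exponentially small event, $\xi(w_k)$, $\eta(w_k)$ and $\kappa(w_k)$ are exponentially close to $\xi(v)$, $v'^{-1}\eta(v)$ and $\kappa(v)+B(v'^{-1},\eta(v))$. After this substitution, the expectation given $v$ is $e^{\theta\cdot\kappa(v)}\check h(\xi(v))(\check P_\theta^{k'}h)(\eta(v))$. This is exponentially small by (R3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
Let $\psi,\check\psi$ have mean zero. Let $Z_b$ be attached to $(\m,\psi)$ and $\check Z_b$ to $(\check\m,\check\psi)$. Put $v_k=s_{-k+1}\cdots s_0$, which has law $\m^k$, and
$$Q(a)=\sum_{k\ge0}\int\Eb\big[Z_b(\eta(v_k))\,\check Z_{a-b-\kappa(v_k)}(\xi(v_k))\big]\,db .$$

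\medskip\noindent\textbf{Claim:} $|Q(a)|\ll e^{-c|a|}$ for all $a\in\Rb^r$.
\medskip

Fix a small $\eps$. By \eqref{eq:Zdecay}, $|Q(a)|\ll\sum_k\Eb e^{-c|a-\kappa(v_k)|}$. So (R1) proves the claim unless $|a-t\lambda|\le\eps t$ for some large $t$, which we now assume.

The function $\psi\cdot\check\psi(\cdot\,e^{-a}\iota)$ has mean $O(e^{-ct})$. After subtracting this mean, it is $O(1)$-tame by Lemma \ref{lem:tame}, and its excess is zero by hypothesis. By \eqref{eq:Zdecay},
\begin{equation}\label{eq:pair}
\int_{|b|\le\eps t}\Eb\big[J_0(b)\psi(x_0e^b)\check\psi(x_0e^{b-a}\iota)\big]\,db=O(e^{-ct}).
\end{equation}
Put $d_k=\delta(\eta^0,\xi^0)+B(v_k,\xi^0)$ and $b_k=a-b-d_k$. By \eqref{eq:frame},
$$x_0e^{b-a}\iota=\Ga\fr(\xi^{-k},\eta^{-k})e^{b_k}.$$
By \eqref{eq:telescope} for the reversed walk, $\sum_{k\ge0}J(s_{-k}^{-1},\xi^{-k},b_k)=\chi(\tau(b_0))$. This equals $1$ outside an event of probability $O(e^{-ct})$. So, up to $O(e^{-ct})$, the left side of \eqref{eq:pair} is the sum over $k$ and the integral over $|b|\le\eps t$ of
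$$\Eb\big[J(s_1,\eta^0,b)\psi(\Ga\fr(\eta^0,\xi^0)e^b)\cdot J(s_{-k}^{-1},\xi^{-k},b_k)\check\psi(\Ga\fr(\xi^{-k},\eta^{-k})e^{b_k})\big].$$

By (R1), the terms with $|k-t|\ge C\eps t$ contribute $O(e^{-ct})$. For the other $k$, outside an event of probability $O(e^{-ct})$, the vectors
$$\kappa(v_k)-k\lambda,\qquad b_k,\qquad\delta(\eta(v_k),\xi^0),\qquad\delta(\xi(v_k),\eta^{-k})$$
are all $O(\eps t)$. Then $\eta^0$, $\xi^{-k}$ and $d_k$ are within $O(e^{-c't})$ of $\eta(v_k)$, $\xi(v_k)$ and $\kappa(v_k)$, by \eqref{eq:cartan}, with $c'$ independent of $\eps$. By \eqref{eq:deriv}, making these three substitutions costs $O(e^{C\eps t-c't})$.

Now integrate out the $s_j$ with $j\ge1$ and those with $j\le-k$. The result is the integrand of $Q(a)$. The omitted ranges of $k$ and $b$ contribute $O(e^{-ct})$ to $Q(a)$, by (R1) and \eqref{eq:Zdecay}. This proves the claim.

\medskip
Thus $\int e^{\theta\cdot a}Q(a)\,da$ is bounded for $\theta$ near $0$. When $\theta$ is real and $\La(\theta)<1$, \eqref{eq:moment} allows us to integrate termwise. By Lemma \ref{lem:factor}, the integral equals
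$$\sum_k\Eb\big[e^{\theta\cdot\kappa(v_k)}Z^\theta(\eta(v_k))\check Z^\theta(\xi(v_k))\big]=\beta_\psi(\theta)\check\beta_{\check\psi}(\theta)\sum_k\Eb e^{\theta\cdot\kappa(v_k)}+O(1).$$
The last sum is $\asymp(1-\La(\theta))^{-1}$. Hence $\beta_\psi\check\beta_{\check\psi}$ vanishes at the real points of $\Sc$. By the identity theorem, one of the two factors vanishes on $\Sc$. Since $\psi$ and $\check\psi$ were arbitrary, the proposition follows.
\end{proof}

\subsection{From vanishing to regularity}

\begin{proposition}\label{prop:sobolev}
If every $\beta_\psi$ vanishes on $\Sc$, then $\nu$ has a density in $H^\eps(\Fc)$ for some $\eps>0$.
\end{proposition}

We measure the oscillation of $\nu$ by the positive non-increasing function
$$N(t)=\sup\Big\{\int\varphi\,d\nu:\ \varphi\in C(\Fc,\Rb),\ |\varphi|\le1,\ \disc(\varphi)\le e^{-t}\Big\}.$$
By mollification, smooth $\varphi$ give the same supremum.

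\begin{lemma}\label{lem:N}
If every $\beta_\psi$ vanishes on $\Sc$, then $N(t)\ll e^{-ct}$.
\end{lemma}

\begin{proof}
Suppose not. Then $N(T)=e^{-o(T)}$ along a sequence of $T$. Applying the pigeonhole principle in $[T/2,T]$, we find $t_n\ge n^2$ such that
$$N_n:=N(t_n-n)=e^{-o(t_n)}\qquad\text{and}\qquad N(t_n)/N_n\to1.$$
Choose smooth $\varphi_n$ with $|\varphi_n|\le1$, $\disc(\varphi_n)\le e^{-t_n}$ and $N_n^{-1}\int\varphi_n\,d\nu\to1$. For real continuous functions $h_n$,
\begin{equation}\label{eq:limsup}
|h_n|\le A\ \text{ and }\ \disc(h_n)\ll e^{-t_n}\quad\Longrightarrow\quad\limsup_nN_n^{-1}\Big|\int h_n\,d\nu\Big|\le A.
\end{equation}

\emph{Step 1: along a subsequence, for all $\ga\in\Ga$ and smooth $\omega$,}
\begin{equation}\label{eq:limit}
N_n^{-1}\int\omega\cdot(\varphi_n\circ\ga)\,d\nu\to\int\omega\,d\nu.
\end{equation}
By \eqref{eq:limsup}, we may assume that the left side converges to $\ell_\ga(\omega)$, where $\ell_\ga$ is a signed measure of total variation at most $1$. Stationarity gives $\ell_\ga=\sum_s\m(s)s_*\ell_{\ga s}$. Since $\ell_{\mathrm{id}}(1)=1$ and $\m$ is admissible, every $\ell_\ga$ is a probability measure. For $0\le\omega\le1$, apply \eqref{eq:limsup} to $\omega\cdot(\varphi_n\circ\ga)+(1-\omega)\cdot(\varphi_n\circ\ga')$. This gives $\ell_\ga(\omega)\le\ell_{\ga'}(\omega)$. So the measures $\ell_\ga$ all coincide. Their common value is stationary, and hence equals $\nu$.

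\medskip
\emph{Step 2: test functions on $X$.} Write $g^+=g[e_1]\in\Fc$. Choose $\omega_0\in C_c^\infty(\Gsf)$ with $\Per\omega_0=1$. Write it as a finite sum $\sum_{p\ge1}\omega_p$ of smooth functions, so that on the support of $\omega_p$ the point $g^+$ lies in the interior of a product $Q_p$ of proper arcs. Integrating $\varphi_n$ from a corner of $Q_p$ gives a function $F_p$ on $Q_p$ with $\partial_1\cdots\partial_rF_p=\varphi_n$ and $|F_p|\ll e^{-t_n}$. Define
$$A_n=\Per\Big(\sum_p\omega_p(g)F_p(g^+)\prod_i|g_ie_1|^2\Big),\qquad\psi_n=U_1\cdots U_rA_n.$$
Then $\psi_n$ has mean zero. The field $U_i$ moves $g^+_i$ with speed $|g_ie_1|^{-2}$, so
\begin{equation}\label{eq:psin}
\psi_n=\Per\Big(\omega_0(g)\varphi_n(g^+)+\sum_p\sum_{I\subsetneq\{1,\dots,r\}}\omega_{p,I}(g)\,\partial_IF_p(g^+)\Big)
\end{equation}
for some fixed $\omega_{p,I}\in C_c^\infty(\Gsf)$. The point $g^+$ is unchanged under right multiplication by upper triangular matrices. So $\psi_n$ and its derivatives in upper triangular directions are $O(1)$, while $A_n$ and its derivatives in those directions are $O(e^{-t_n})$.

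Let $Z_b$ and $Z_{b,l}$ be attached to $\psi_n$.

\medskip
\emph{Step 3: $|\ip{\check\nu_\theta,Z_b}|\ll N_n$, uniformly in $n$, $b$ and small complex $\theta$.} We may assume that $b$ lies in the slab, so that $b_j\ge-C$ for some $j$. We have $\ip{\check\nu_\theta,Z_{b,l}}=\sum_s\m(s)\int H_s\,ds_*\nu$, where $H_s(\xi)=\ip{\check\nu_\theta,h_s(\cdot,\xi)}$ and
$$h_s(\eta,\xi)=J(s,\eta,b)\rho_l(\eta,\xi)\psi_n(\Ga\fr(\eta,\xi)e^b).$$
By \eqref{eq:deriv} and Step 2, $|h_s|\ll1$ and $|\partial_{\eta_j}h_s|\ll\dist(\eta_j,\xi_j)^{-1}$. Proposition \ref{prop:partial} with $t=0$ gives $|H_s|\ll1$.

To bound the discrepancy of $H_s$, note that
\begin{equation}\label{eq:primitive}
\psi_n(\Ga\fr(\eta,\xi)e^b)=e^{-\tau(b)}\prod_i\sin^2(\eta_i-\xi_i)\cdot\partial_{\xi_1}\cdots\partial_{\xi_r}\big[A_n(\Ga\fr(\eta,\xi)e^b)\big].
\end{equation}
For a product of arcs $Q$, integrate by parts once in each variable in $\int_Qh_s(\eta,\xi)\,d\xi$. The weight $\sin^2(y)\rho(e^l\sin y)$ and its first derivative are $O(|\sin y|)$, and its second derivative is $O(1)$, uniformly in $l$. This absorbs the singularity in \eqref{eq:deriv}. So the integral and its $\eta_j$-derivative are both $O(e^{-t_n})$. Applying Proposition \ref{prop:partial} again, we get $\disc(H_s)\ll e^{-t_n}$. Hence $|\int H_s\circ s\,d\nu|\ll N_n$, and we let $l\to\infty$.

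\medskip
\emph{Step 4: $N_n^{-1}\ip{\check\nu,Z_b}\to\Eb J_0(b)$ for each fixed $b$.} First consider $Z_b-Z_{b,l}$, for which $\rho_l$ is replaced by $1-\rho_l$. The corresponding functions $H_s$ are continuous. They are $O(e^{-cl})$ by (R2) for $\check\nu$, and have discrepancy $O(e^{-t_n})$ by \eqref{eq:primitive}. By \eqref{eq:limsup}, they contribute $O(e^{-cl})$ in the limit.

In $Z_{b,l}$, only finitely many $\ga$ contribute to the periodization \eqref{eq:psin}. For $j\notin I$, the functions $\partial_IF_p$ and $\partial_j\partial_IF_p$ are bounded, and $\partial_IF_p$ has discrepancy $O(e^{-t_n})$. By Proposition \ref{prop:partial}, the terms containing $\partial_IF_p$ contribute $O(e^{-ct_n})=o(N_n)$. To the other terms we apply \eqref{eq:limit}, and then use $\Per\omega_0=1$. The limit is $\Eb[J_0(b)\rho_l(\eta^0,\xi^0)]$. Now let $l\to\infty$.

\medskip
\emph{Step 5: the contradiction.} For small $y\in\ker\tau$, put $\theta=iy+p(iy)\mathbf{1}\in\Sc$ and $q_n(y,b)=e^{p(iy)\tau(b)}\ip{\check\nu_\theta,Z_b}$. Since $\beta_{\psi_n}(\theta)=0$,
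$$\int e^{iy\cdot b}q_n(y,b)\,db=0.$$
By Step 3 and Cauchy's estimates, each $y$-derivative of $q_n$ is $O(N_n)$. Choose $\widehat K\in C_c^\infty(\ker\tau)$ such that $K(b)=\int\widehat K(y)e^{iy\cdot b}dy$ is non-negative and not identically zero. For large $M$ and $b$ in the slab, integration by parts gives
$$\int\widehat K(y)e^{iy\cdot b/M}q_n(y/M,b)\,dy=K(b/M)q_n(0,b)+O\big(N_nM^{-1}(1+|b|/M)^{-r}\big).$$
The left side has integral zero over the slab. Divide by $N_n$ and let $n\to\infty$. By Steps 3 and 4 and dominated convergence,
$$\int K(b/M)\,\Eb J_0(b)\,db=O(M^{r-2}).$$
But $\Eb J_0(b)$ depends only on $\tau(b)$, and its integral in this variable is $\tau(\lambda)>0$. So the left side is a positive constant times $M^{r-1}$. This is absurd for large $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sobolev}]
Let $\Delta_T$ now denote the Littlewood--Paley projections in all variables. If $|\varphi|\le1$, then $\disc(\Delta_T\varphi)\ll e^{-T}$. So Lemma \ref{lem:N} gives $\norm{\Delta_T\nu}_{L^1}\ll e^{-cT}$. In particular $\nu$ is absolutely continuous, and the bound $N(t)$ also applies to measurable $\varphi$. By Lemma \ref{lem:tame}(1) and (3),
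$$\Big|\Phi_\psi(\eta,a)-\int\psi\Big|\ll\norm{\psi}e^{-c|a|}\qquad(a\in\Cc).$$

Let $Q\subset\Fc$ be a cube of side $e^{-T}$. Let $\psi=\Per(\omega(g)\varphi(g^+))$, where $\varphi$ is a bump function adapted to $Q$, and $\omega$ is a fixed bump function equal to $1$ on a large compact set. Then $\psi\ge0$, $\int\psi\ll\Leb(Q)$ and $\norm{\psi}\ll e^{CT}$. Since $x_0e^{\sigma_n}$ has the same law as $x_0$, (R2) and (R1) give, for small $\eps$,
\begin{align*}
\nu(Q)\ll\int_{|b|\le1}\Eb\,\psi(x_0e^{\sigma_n+b})\,db&\le\int_{|a-n\lambda|\le\eps n}\Eb\,\psi(x_0e^a)\,da+O(e^{CT-cn})\\
&\ll n^r\big(\Leb(Q)+e^{CT-cn}\big).
\end{align*}
Taking $n$ to be a large multiple of $T$, we get $\nu(Q)\ll T^r\Leb(Q)$. Hence $\norm{\Delta_T\nu}_\infty\ll T^r$, and so $\norm{\Delta_T\nu}_{L^2}^2\ll T^re^{-cT}$.
\end{proof}

\section{Proof of Theorem \ref{thm:irregular}}

In this section we make no assumption on the entropy. Write $\Gsf=\Gsf_1\times\Gsf'$ and $\Fc=\Tb\times\Fc'$. For a density $f$, let $gf$ be the density of $g_*(f\Leb)$. The norm of $g$ on $L^2(\Tb;H^\eps(\Fc'))$ is $O(e^{C|\kappa(g)|})$. Let $L$ be the maximum of $\kappa_1$ on the support of $\m$. The \emph{wall} of a geodesic $\ell\subset\mathbb{H}^2$ is
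$$\mathcal{W}_\ell=\{g\in\Gsf:\dist(g_1o,\ell)\le L\}.$$
Suppose, for a contradiction, that $\nu$ has a density $f\in H^\eps(\Fc)$.

\subsection{A wall determines boundary values}

\begin{proposition}\label{prop:wall}
There is $\alpha\in(0,\eps)$ with the following property. Let $\ell$ be a geodesic, and let $I\subset\Tb$ be one of the two open arcs it bounds. If $u\in L^2(I;H^{-\alpha}(\Fc'))$ and $\ip{u,\ga f}=0$ for all $\ga\in\Ga\cap\mathcal{W}_\ell$, then $u=0$.
\end{proposition}

\begin{proof}
Let $I'$ be the other arc, and suppose that $\ga\in\Ga$ has $\ga_1o$ on the side of $I'$. A path $(\ga w_n)$ which converges to $I\times\Fc'$ must visit $\mathcal{W}_\ell$. Let $p_n(z)$ be the probability that its first visit is at time $n$ and at $z$. By the Markov property,
$$1_I\,\ga f=\sum_nf_n,\qquad f_n=1_I\sum_{z\in\Ga\cap\mathcal{W}_\ell}p_n(z)\,zf.$$
If $\ga w_n\in\mathcal{W}_\ell$, then the sum of $B_1(w_n^{-1},\cdot)$ over the two endpoints of $\ga_1^{-1}\ell$ is bounded. So (R1) gives $\norm{f_n}_{L^1}\ll_{\ga,\ell}e^{-cn}$, with $c$ independent of $\ga$ and $\ell$.

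Since $0\le f_n\le\ga f$, and $f\in L^p$ for some $p>2$ by Sobolev embedding, the $L^2$ norms also decay exponentially. The norms in $L^2(\Tb;H^\eps)$ are $O_\ga(e^{Cn})$. By interpolation, the series converges in $\mathcal{B}:=L^2(\Tb;H^\alpha(\Fc'))$ for small $\alpha$. Therefore $\ip{u,\ga f}=0$.

We now let $\ga$ tend to $I'$. Fix smooth compactly supported functions $\omega_1$ on $I'$, $\omega_2\ge0$ on $\Rb$, and $\omega_3$ on $(\mathbb{H}^2)^{r-1}$, with $\omega_2\ne0$. Put
$$\Omega_t(g)=\omega_1(\xi_1(g))\,\omega_2(\kappa_1(g)-t)\,\omega_3(g'o),\qquad T_th=1_I\sum_\ga\Omega_t(\ga)\,\ga h .$$
We have shown that $\ip{u,T_tf}=0$ for large $t$. The sum has $O(e^t)$ terms. In each of them $\ga'$ is bounded and $\ga_1^{-1}$ has derivative $\asymp e^{-t}$ on $I$. The arcs $\ga_1^{-1}I$ have bounded overlap, since two of them can meet only if the corresponding points $\ga^{-1}o$ are at bounded distance. By the Cauchy--Schwarz inequality, the operators $T_t$ are uniformly bounded on $\mathcal{B}$.

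Let $h$ be smooth, fix a point of $I\times\Fc'$, and let $F_t(g)$ be the value of $\Omega_t(g)\,gh$ there. Then $F_t=O(e^{-t})$, and a unit neighborhood of its support has volume $O(e^t)$. Moreover $F_t(v^{-1}gv')=F_t(g)+O(\varrho e^{-t})$ when $v,v'$ are within $\varrho$ of the identity. Averaging $\sum_\ga F_t(v^{-1}\ga v')$ over such $v,v'$ and using mixing, we get $\sum_\ga F_t(\ga)=\int F_t+o(1)$.

The function $\Omega_t$ is right invariant under rotations, so in $\int F_t$ we may replace $h$ by its mean. By \eqref{eq:cartan}, $T_th$ therefore converges weakly in $\mathcal{B}$ to a fixed positive multiple of
$$\Big(\int h\Big)\cdot1_I(\xi_1)\int\frac{\omega_1(\eta)\,d\eta}{\sin^2(\eta-\xi_1)}\cdot\int_{\Gsf'}\omega_3(g'o)\,(g'1)(\xi')\,dg' .$$
By uniform boundedness, this also holds for $h=f$. Varying $\omega_1$ and $\omega_3$, we get
$$\int_I\frac{\ip{u(\xi_1),g'1}}{\sin^2(\eta-\xi_1)}\,d\xi_1=0\qquad\text{for all }\eta\in I',\ g'\in\Gsf'.$$

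In an affine coordinate in which $I$ is bounded, this says that the derivative of a Cauchy transform vanishes near $\infty$. So all moments vanish, and $\ip{u(\xi_1),g'1}=0$ for almost every $\xi_1$. The Poisson kernels $g'1$ span a dense subspace of $H^\alpha(\Fc')$. Hence $u=0$.
\end{proof}

\subsection{A twisted Bergman space}
Identify $\mathbb{H}^2$ with the unit disc $\Db$ and $\Tb$ with its boundary.

\begin{lemma}\label{lem:bergman}
For each $\eps'>0$, there are a cocompact Fuchsian group $\Pi$, a representation $\pi:\Pi\to\mathsf{GL}(4,\Cb)$, and a non-zero Hilbert space $\Hc$ of holomorphic maps $\Db\to\Cb^4$ such that:
\begin{enumerate}
\item the formula $g\cdot u=\pi(g)\,u\circ g^{-1}$ defines a unitary representation of $\Pi$ on $\Hc$ which is contained in a multiple of $\ell^2(\Pi)$;
\item taking boundary values is a bounded injection $\Hc\to H^{-\eps'}(\Tb)^4$.
\end{enumerate}
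\end{lemma}

\begin{proof}
Fix a closed hyperbolic surface and a $\varrho$-dense finite subset of even cardinality. Let $\Pi\backslash\Db$ be a double cover branched exactly over this set. The covering lifts to a holomorphic map $h:\Db\to\Db$, which is equivariant for a homomorphism $h_*$ of surface groups.

If $\varrho$ is small, then $h$ is $\eps'$-Lipschitz for the hyperbolic metric. Indeed, suppose its hyperbolic derivative at $z$ exceeds $\eps'$. By Landau's theorem, $h$ has an inverse branch on a disc about $h(z)$ whose radius depends only on $\eps'$. This disc contains a branch value. That is impossible, since every preimage of a branch value is a critical point.

Lift both surface groups to $\mathsf{SU}(1,1)$, and let $\pi(g)=g\otimes h_*(g)$. Choose $g_z\in\mathsf{SU}(1,1)$ with $g_z0=z$, and put $|v|_z=|(g_z^{-1}\otimes g_{h(z)}^{-1})v|$. Let $\Hc$ consist of the holomorphic $u$ with
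$$\norm{u}^2=\int_\Db|u(z)|_z^2\,\frac{dA(z)}{(1-|z|^2)^2}<\infty .$$
The norms $|\cdot|_z$ are equivariant, which gives (1). The Lipschitz bound gives $|v|^2(1-|z|^2)^{1+\eps'}\ll|v|_z^2$. So for $u=\sum u_nz^n$,
$$\sum_n(n+1)^{-\eps'}|u_n|^2\asymp\int_\Db|u|^2(1-|z|^2)^{\eps'-1}dA\ll\norm{u}^2,$$
which gives (2).

It remains to find a non-zero element. The hyperbolic Laplacian of $-\log(1-|z|^2)$ is $1$. That of $-\log(1-|h|^2)$ is the square of the hyperbolic derivative of $h$, which is a $\Pi$-invariant function with mean $b>0$. Solving the Poisson equation on $\Pi\backslash\Db$, we find a holomorphic $F$ with $|F|^2(1-|h|^2)\asymp(1-|z|^2)^b$. For $u(z)=F(z)\,(z,1)\otimes(h(z),1)$ we get
$$|u(z)|_z^2=|F|^2(1-|z|^2)(1-|h|^2)\asymp(1-|z|^2)^{1+b}.$$
Since $b>0$, this $u$ lies in $\Hc$.
\end{proof}

\subsection{The dimension count}
Fix a geodesic $\ell$, an arc $I$ bounded by it, and a hyperbolic cyclic group $\Zb<\Gsf_1$ with axis $\ell$. Give $I$ the measure which is invariant under all translations along $\ell$. It dominates a multiple of Lebesgue measure. Apply Lemma \ref{lem:bergman} with $\eps'=\alpha/r$, and put
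$$\mathsf{D}=\Zb\times\Pi^{r-1}<\Gsf,\qquad\Ec=L^2(I)\otimes\Hc^{\otimes(r-1)},\qquad V=(\Cb^4)^{\otimes(r-1)}.$$
The unitary representation of $\mathsf{D}$ on $\Ec$ is contained in a multiple of $\ell^2(\mathsf{D})$. Since $L^2(I)$ is an infinite multiple of $\ell^2(\Zb)$, the representation $\Ec$ is an infinite multiple of a non-zero one.

The space $\Ec$ injects continuously into $L^2(I;H^{-\alpha}(\Fc'))\otimes V$. So for $g\in\Gsf$, the map $u\mapsto\ip{u,gf}$ is a bounded operator $\Ec\to V$, which depends continuously on $g$. Let $\Ec_g$ be the orthogonal complement of its kernel. Then $\dim\Ec_g\le\dim V$. For $d\in\mathsf{D}$, the vectors $\ip{d\cdot u,dgf}$ and $\ip{u,gf}$ differ by an invertible matrix, so $d\cdot\Ec_g=\Ec_{dg}$.

For a coset $x=g\Ga$, apply Proposition \ref{prop:wall} to the geodesic $g_1^{-1}\ell$ and to the components of $u\circ g$. We find that
\begin{equation}\label{eq:span}
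\text{the spaces }\Ec_z,\ z\in x\cap\mathcal{W}_\ell,\text{ span a dense subspace of }\Ec .
\end{equation}

The group $\mathsf{D}$ acts on $\mathcal{W}_\ell$ with a relatively compact Borel fundamental domain $\mathcal{W}_0$, and the sets $x\cap\mathcal{W}_0$ have bounded cardinality. So there are finitely many bounded measurable maps $u_1,\dots,u_q:\Gsf/\Ga\to\Ec$ whose values at $x$ span $\sum_{z\in x\cap\mathcal{W}_0}\Ec_z$. The values of $(d\cdot u_i)(x)=d\cdot u_i(d^{-1}x)$ span the corresponding space for $d\mathcal{W}_0$.

By \eqref{eq:span}, the maps $u_1,\dots,u_q$ generate $L^2(\Gsf/\Ga;\Ec)$ as a Hilbert module over the finite von Neumann algebra $L^\infty(\Gsf/\Ga)\rtimes\mathsf{D}$. Its von Neumann dimension is therefore at most $q$; see \cite{Luck}. But this module is an infinite multiple of a non-zero module, so its dimension is infinite. This contradiction proves Theorem \ref{thm:irregular}. \qed

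\section{Proofs of Theorems \ref{thm:main} and \ref{thm:drop}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Ga$ is irreducible, combine Theorem \ref{thm:regular} with Theorem \ref{thm:irregular} for $\m$ and for $\check\m$.

Otherwise, $\Ga$ projects onto an irreducible cocompact lattice in a product of fewer factors \cite[Chapter V]{Rag}. The image of $\m$ is finitely supported and admissible, and its stationary measure is the image of $\nu$. This image is singular, by the irreducible case or, if there is only one factor, by \cite{Benard,KT}. Hence $\nu$ is singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
Theorems \ref{thm:regular} and \ref{thm:irregular} give $h_\m<\lambda_1+\lambda_2$. Say $\lambda_1\ge\lambda_2$, and let $\eps>0$. By the Shannon theorem for random walks \cite{KV}, almost surely $w_n$ lies, for all large $n$, in a deterministic set of at most $e^{(h_\m+\eps)n}$ elements. By (R1), for all large $n$ the point $\xi^0$ lies in the rectangle about $\xi(w_n)$ with sides $e^{-(\lambda_i-\eps)n}$. Cut these rectangles into squares and let $\eps\to0$. We find that $\nu$ is carried by a set of Hausdorff dimension at most
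$$(h_\m+\lambda_1-\lambda_2)/\lambda_1<2 .\qedhere$$
\end{proof}

\end{document}
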